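\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\bO}{\mathbf O}
\newcommand{\PP}{\mathbb P}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\tl}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{DAHA approach to non-reduced plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the DAHA superpolynomial of an algebraic link, colored by arbitrary Young diagrams, counts nested ideals on thickenings of the corresponding plane curve singularity over any finite field. This is a $q,t$-version of Maulik's theorem on colored HOMFLY-PT polynomials. Rows give the Hilbert schemes of all non-reduced plane curves, and columns give flags of ideals. Adding flags along a smooth curve recovers the whole DAHA pre-polynomial. As an application, we find the number of semistable sheaves on an arbitrary curve in a surface whose canonical class is non-positive on its components. This includes every Hitchin fiber for $GL_n$.
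\end{abstract}

\maketitle
{\small\tableofcontents}

\setcounter{section}{-1}
\section{\sc Introduction}

This paper determines what the DAHA superpolynomials of algebraic links, introduced by Cherednik and Danilenko \cite{CD2}, count when the colors are arbitrary. The answer is in terms of ideals on non-reduced curves. The same superpolynomials turn out to be the local factors in the count of semistable sheaves on a curve in a surface. The curve may be singular, reducible and non-reduced at once.

\subsection{\bf Overview}

\subsubsection{\sf Nested ideals}
Let $\kk$ be the field with $L$ elements. Let $\phi_1,\ldots,\phi_\kappa\in\cO=\kk[[x,y]]$ be the branches of a plane curve singularity, and attach a Young diagram $\la^i$ to $\phi_i$. The $j$th rows of these diagrams define the curve $\Phi_j=\prod_i\phi_i^{\la^i_j}$. Consider the sequences of ideals $I_j\subset\cO$ of finite codimension such that
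\begin{equation}\label{nested}
(\Phi_j/\Phi_{j+1})\,I_{j+1}\subset I_j\quad(j\ge1),\qquad I_j=\cO\quad(j\gg0).
\end{equation}
Main Theorem \ref{MAIN} gives, up to a monomial factor,
\begin{equation}\label{intro}
\sum_{(I_j)}t^{\sum_j\dim\cO/I_j}=
\frac{\widehat\cH^{\emptyset}(q,t,a=0)}{\prod_i\prod_{\square\in\la^i}(1-q^{arm(\square)}t^{leg(\square)+1})},\qquad q=Lt,
\end{equation}
where $\widehat\cH^\emptyset$ is the unreduced colored DAHA superpolynomial of the link.

If all diagrams are rows, the left side is the Hilbert zeta function of $\Phi_1=0$, and $\Phi_1$ can be any nonzero element of the maximal ideal. If all are columns of height $n$, it counts flags of $n$ ideals on the reduced curve. The theorem also recovers the dependence on $a$, and even the entire symmetric function from which the superpolynomial is obtained.

\subsubsection{\sf Curves on surfaces}
For a curve on a projective surface, the series \eqref{intro} at the singular points combine with the zeta functions of the components into one sum over colorings. We show that its logarithm gives the weighted number of semistable sheaves with any prescribed support (Theorem \ref{GLOBAL}). In particular, the number of points of an arbitrary Hitchin fiber is expressed through the colored links of the spectral curve. For a configuration of rational curves the sum is of the kind used in refined Chern--Simons theory for plumbed $3$-manifolds.

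\subsubsection{\sf The method}
We count all one-dimensional sheaves with a section and divide by the count without sections. Serre duality turns the ratio into a sum over chains of sheaves, whose local form is \eqref{nested}. The ratio can also be computed directly in two situations. On $\PP^1\times\mathbb A^1$ this produces the Macdonald polynomials. Under a blow-up it produces the automorphism $\tau_-$ of DAHA. The rest is an induction along the resolution of the singularity.

\subsubsection{\sf What is not proved}
Our results concern numbers of points and, over $\mathbb C$, weight polynomials. We make no claim about individual cohomology groups, positivity or Khovanov--Rozansky homology. Non-algebraic links are not considered.

\subsection{\bf Brief history}

\subsubsection{\sf Hilbert schemes and links}
The relation of the Hilbert schemes of a reduced germ to its link was conjectured in \cite{ObS} and refined in \cite{ORS}. Colors were added by Diaconescu, Hua and Soibelman \cite{DHS}, and Maulik \cite{Ma} proved the colored statement for Euler characteristics, that is, for $q=t$. Our induction on blow-ups follows his strategy. Refined colored versions serve as a conjectural input in the theory of wild character varieties; see \cite{CDDNP}.

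On the DAHA side, the comparison with the series of \cite{ORS} was proposed for uncolored links in \cite[Conjecture 5.3(iv)]{CD2}; see also \cite{C2}. Motivic models for one branch, uncolored or colored by columns, are due to Cherednik and Philipp \cite{CP1,CP2}. For the related counts on reduced germs see \cite{KTs,KTr,Br26}. Among singular non-reduced germs, the nodes $x^uy^v=0$ were studied by Luan \cite{Lu} and by Huang, Jiang and Oblomkov \cite{HJO2}. Quot schemes of torus knot singularities are treated in \cite{HJO1}. The point of the present paper is that both the singularity and the diagrams are arbitrary.

\subsubsection{\sf Counting sheaves}
The chains we count are points of the nested Hilbert schemes that occur as torus-fixed loci on local surfaces \cite{GSY}. Writing a stable pair series as a ratio is standard in Hall algebra theory \cite{Bri}. Bundles with nilpotent endomorphisms were counted by Schiffmann \cite{Sch} and Mellit \cite{Me}; the idea of recognizing Macdonald polynomials by orthogonality on $\PP^1$ is Mellit's. Our treatment of blow-ups uses the sheaves of Nakajima and Yoshioka \cite{NY}.

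\section{\sc DAHA preliminaries}

\subsection{\bf Macdonald polynomials}
Let $\Lambda$ be the ring of symmetric functions in $z_1,z_2,\ldots$ over $\mathbb Q(q,t)$, and let $P_\la$ be the monic Macdonald polynomials \cite[Ch.~VI]{Mac}. Diagrams are added row by row. We put $n(\la)=\sum(j-1)\la_j$, $(\la,\mu)=\sum\la_j\mu_j$, and
\begin{gather*}
c_\la=\prod_{\square\in\la}(1-q^{arm}t^{leg+1}),\qquad
c'_\la=\prod_{\square\in\la}(1-q^{arm+1}t^{leg}),\\
\theta_\la=t^{n(\la)}q^{-n(\la^{tr})},\qquad \nabla P_\la=\theta_\la P_\la,\qquad
\ep_\la=(q^{-\la_1},q^{-\la_2}t,q^{-\la_3}t^2,\ldots).
\end{gather*}
Note that $\theta_{\la+\mu}=\theta_\la\theta_\mu q^{-(\la,\mu)}$. We write $\ep_0$ for $\ep_\emptyset$. The evaluation and duality formulas are
\begin{equation}\label{dual}
P_\la(\ep_0)=t^{n(\la)}/c_\la,\qquad
P_\la(\ep_\mu)/P_\la(\ep_0)=P_\mu(\ep_\la)/P_\mu(\ep_0).
\end{equation}

For $f\in\Lambda$, let $f^\sharp(w)$ be obtained by the substitution $p_k\mapsto p_k(w)/(1-t^k)$. Thus $f^\sharp(1,0,\ldots)=f(\ep_0)$. Put $B_\la=\sum_{(i,j)\in\la}q^{j-1}t^{1-i}$. Then
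\begin{align}
\sum_\la\frac{c_\la}{c'_\la}P^\sharp_\la(w)P^\sharp_\la(w')&=\Pi(w,w'):=\prod_{i,j}\prod_{k,l\ge0}\frac1{1-q^kt^lw_iw'_j},\label{cauchy}\\
\sum_\la\frac{c_\la}{c'_\la}B_\la P^\sharp_\la(w)P^\sharp_\la(w')&=\frac{t\,\Pi(w,w')}{(1-q)(1-t)}\sum_{n\ge1}t^{-n}e_n(w)e_n(w').\label{cauchyB}
\end{align}
The second formula results from applying to the first the operator $D_0$ of \cite{GHT} with parameters $q,t^{-1}$. Its eigenvalue on $P_\la^\sharp$ is $1-(1-q)(1-t^{-1})B_\la$. A specialization of \eqref{cauchy} gives
\[
\Omega(z):=\prod_i\prod_{k\ge1}(1+q^kz_i)=\sum_\mu o_\mu P_\mu(z),\qquad o_\mu=q^{|\mu|+n(\mu^{tr})}/c'_\mu .
\]
Directly from the product,
\begin{equation}\label{omega}
\Omega(Q\ep_\la)=\Omega(Q\ep_0)\,\bigl(\theta_\la Q^{|\la|}+\text{lower powers of }Q\bigr).
\end{equation}
All these formulas remain valid at $q=Lt$ with $L>1$, since no factor $1-q^it^j$ with $(i,j)\ne(0,0)$ vanishes there.

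\subsection{\bf The automorphisms}
The spherical DAHA of $GL_N$ acts on symmetric polynomials in $z_1,\ldots,z_N$. It contains the multiplication operators $f(X)$ and the Macdonald operators $f(Y)$, where
\[
f(Y)P_\la=f(q^{-\la_1},\ldots,q^{-\la_N}t^{N-1})P_\la .
\]
The \emph{coinvariant} is $\{H\}=(H\cdot1)(1,t,\ldots,t^{N-1})$. There are automorphisms $\tau_\pm$ and an anti-involution $\varphi$ with
\begin{equation}\label{daha}
\begin{gathered}
\tau_-(H)=\nabla H\nabla^{-1},\qquad \tau_+=\varphi\tau_-\varphi,\qquad \varphi(f(X))=f(Y),\\
\tau_+(f(Y))=\tau_-(f(X)),\qquad \{\varphi(H)\}=\{H\}.
\end{gathered}
\end{equation}
Moreover, $\tau_+$ is the conjugation by the Gaussian. See \cite{C1} and \cite[Section 1, Lemma 3.1]{CD2}. Our $\varphi$ is the one used there composed with $\iota$, and we have rescaled $X,Y$ by constants.

A word in $\tau_\pm$ sends $f(X)$ to an operator $\gamma_{r,s}(f(X))$ that depends only on the first column $(r,s)$ of its matrix. For $r>0$, $s\geq 0$ these operators are compatible with the restrictions $z_N=0$, so they act on $\Lambda$; see \cite{SV,GN}. The eigenvalues of $f(Y)$ are polynomials in $t^N$. Hence the coinvariant of a product of such operators is a polynomial in $t^N$. Unless a rank is specified, $\{\cdot\}$ denotes its value at $t^N=0$. Thus $\{f(X)\}=f(\ep_0)$, and $f(Y)$ has the eigenvalues $f(\ep_\la)$.

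\subsection{\bf Two identities}
The following is a form of \cite[Theorem 3.9]{CD2}. It holds in every rank.

\begin{lemma}\label{PAIR}
Let $u=\varphi(A)\cdot1$ and $v=B\cdot1$. Then
\[
\{AB\}=\{v(Y)u(X)\},\qquad \{\tau_+(A)\,\tau_-(B)\}=\{\nabla(uv)\}.
\]
\end{lemma}

\begin{proof}
The number $\{AB\}$ depends on $B$ only through $v$. Applying $\varphi$, we see that it depends on $A$ only through $u$, and we get the first formula. By \eqref{daha}, both $A'=\tau_+(A)$ and $A'=\tau_-(u(X))$ satisfy $\varphi(A')\cdot1=\nabla u$. So the former can be replaced by the latter, which gives the second formula.
\end{proof}

The next lemma is a version of the Cherednik--Macdonald--Mehta identity; compare \cite{GHT}.

\begin{lemma}\label{MEHTA}
If $g\in\Lambda$ is homogeneous of degree $n$, then
\begin{equation}\label{mehta}
\sum_\mu o_\mu\,g(\ep_\mu)P_\mu(z)=\Omega(z)\bigl(\nabla g+\text{terms of degree}<n\bigr).
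\end{equation}
Consequently, a symmetric function of degree $<n$ that vanishes at all $\ep_\mu$ with $|\mu|<n$ is zero.
\end{lemma}

\begin{proof}
In $N$ variables,
\[
e_k(Y)=t^{\binom k2}\sum_{|I|=k}\ \prod_{i\in I,\,j\notin I}\frac{z_i-tz_j}{z_i-z_j}\ \prod_{i\in I}T_i,\qquad T_i:z_i\mapsto z_i/q .
\]
Conjugation by $\Omega$ inserts the factor $\prod_{i\in I}(1+z_i)$. The part of highest degree has the factor $\prod_{i\in I}z_i$, so it equals $\tau_+(e_k(Y))=\nabla e_k(X)\nabla^{-1}$. Therefore $g(Y)\Omega=\Omega\,(\nabla g+\ldots)$. The left side of \eqref{mehta} is $g^+(Y)\Omega$, where $g^+=g(z_1,\ldots,z_N,t^N,t^{N+1},\ldots)$ differs from $g$ only in lower degrees. This proves \eqref{mehta}.

In the last claim, the left side of \eqref{mehta} has no terms of degree $<n$. So the bracket on the right vanishes, and so does the top part of the function.
\end{proof}

\section{\sc Colored singularities}

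\subsection{\bf Pre-polynomials}
A \emph{colored germ} $G$ is a finite set of distinct irreducible curves $C_i=\{\phi_i=0\}$, $\phi_i\in\cO$, with diagrams $\la^i$. Empty diagrams are allowed. Let $m_i$ be the multiplicity of $C_i$, and let $D$ be a smooth germ that is not a branch. We put
\[
\nu(G)=\sum m_i\la^i,\quad \nu(G,D)=\sum(C_i\cdot D)\la^i,\quad
\langle G\rangle=\sum_{i<i'}(C_i\cdot C_{i'})(\la^i,\la^{i'}).
\]
The curve $D$ colored by $\la$ is denoted by $D_\la$.

We denote by $E$ the exceptional curve of the blow-up of the origin, and by $G_p$ the germ of the strict transform at a closed point $p\in E$. \emph{At a closed point of degree $d$, all local series are formed over the residue field, and then $q,t,z_k,w_k$ are replaced by their $d$th powers.}

\begin{definition}\label{OPER}
Regard the axes $D=\{x=0\}$ and $D'=\{y=0\}$ as branches of $G$, with possibly empty colors $\la,\mu$. If there are no other branches, put $\bO(G;D,D')=P_\la(Y)P_\mu(X)$.

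Otherwise blow up the origin. Let $0,\infty\in E$ be the points on the strict transforms $\tl D,\tl D'$. Put
\[
\bO(G;D,D')=\tau_+\bigl(\bO(G_0;\tl D,E)\bigr)\ \tau_-\Bigl(\prod_{p\ne0,\infty}f_p(X)\cdot\bO(G_\infty;E,\tl D')\Bigr).
\]
Here $f_p=\bO(G_p;E,D_p)\cdot1$, and $D_p$ is any smooth germ transversal to $E$. We take $D_p=G_p$ when $G_p$ is such a germ.

When $D$ has the empty color, the \emph{pre-polynomial} is $f(G,D)=\bO(G;D,D')\cdot1\in\Lambda$. The \emph{superpolynomial} $\cH(G;q,t,a)$ is its image under $p_k\mapsto(1-(-a)^k)/(1-t^k)$.
\end{definition}

The recursion stops. Indeed, each branch eventually becomes smooth and transversal to the last exceptional curve, and it separates from the other branches and from every axis different from it. By induction, $\varphi(\bO(G;D,D'))=\bO(G;D',D)$.

Unwinding the definition, $\bO$ is an ordered product of operators $\gamma_{r,s}(f(X))$, one for each side of the Newton polygon. If there is a single side at every stage, then $f(G,D)$ is the pre-polynomial of the positive tree in \cite[Definition 4.1]{CD2}, built from monic $P_\la$. Two sides at the first stage give the twisted unions. In general one obtains products of knot operators as in \cite[Section 9.5]{CD2}. The series $\widehat\cH^\emptyset$ of \cite[Theorem 5.1]{CD2} uses $J_\la=c_\la P_\la$, so it equals $\cH(G)\prod_ic_{\la^i}$ up to a monomial.

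\subsection{\bf Chains}
From now on $\kk$ has $L$ elements and $q=Lt$. Let $Z(G)$ be the left side of \eqref{intro}.

It is convenient to dualize. Let $R_j=\cO/\Phi_j$, let $K_j$ be its total quotient ring, and let $u:K_j\to K_{j+1}$ be the natural map. A \emph{lattice} is a finitely generated $\cO$-submodule of $K_j$ that spans $K_j$. Its \emph{degree} is its length relative to $R_j$. The functor $\Ext^1_\cO(-,\cO)$ identifies the sequences \eqref{nested} with the \emph{chains} of lattices
\[
1\in A_1,\qquad u(A_j)\subset A_{j+1},
\]
and $\deg A_j=\dim\cO/I_j$.

Let $D=\{x=0\}$ not be a branch. A \emph{flagged chain} consists of lattices $A_j=A^0_j\supset A^1_j\supset\dots\supset A^r_j=xA_j$ in $K_j$ such that
\[
1\in A_1,\qquad x\,u(A_j^{k-1})\subset A^k_{j+1}\quad(1\le k\le r).
\]
We put
\[
Z(G,D)=\sum t^{\sum_j\deg A_j}\prod_{k=1}^rw_k^{\sum_j\dim A_j^{k-1}/A_j^k}.
\]
This is a homogeneous polynomial in $w$ with coefficients in $\mathbb Q((t))$. Setting $w_r=0$ lowers $r$ by one, and $Z(G,D)(1,0,\ldots,0)=Z(G)$. So we may always take $r$ large and prime to $L$.

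\subsection{\bf Main theorem}

\begin{maintheorem}\label{MAIN}
Let $G$ be any colored germ over the field with $L$ elements, and let $q=Lt$. Below, $q^\bullet t^\bullet$ is a monomial determined by the colors and the combinatorics of the recursion in Definition \ref{OPER}.

(i) {\sf Pre-polynomials.} For every smooth germ $D$ that is not a branch,
\[
Z(G,D)=q^\bullet t^\bullet\,f(G,D)^\sharp(w).
\]

(ii) {\sf Nested ideals.} One has $Z(G)=q^\bullet t^\bullet\,\cH(G;q,t,0)$.

(iii) {\sf Non-reduced curves.} Let the colors be the rows $(n_i)$, and let $R=\cO/\prod\phi_i^{n_i}$. Denote by $g(I)$ the minimal number of generators of an ideal $I\subset R$ of finite codimension. Then
\[
\sum_{I\subset R}t^{\dim R/I}\prod_{k=0}^{g(I)-1}(1+aL^k)=q^\bullet t^\bullet\,\cH(G;q,t,a).
\]
\end{maintheorem}

{\sf Comments.} Part (i) shows that $f(G,D)$ does not depend on the auxiliary axes, up to a monomial. Lemma \ref{PAIR} in rank $N$ then shows that $\cH(G)$ does not depend on $D$. In (ii) and (iii) the monomial is fixed by the constant term $1$ on the left. The proof occupies the next four sections.

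\section{\sc Chains on a surface}

\subsection{\bf Flagged sheaves}
Let $S$ be a smooth projective surface over $\kk$, and let $\cC=\bigcup C_i$ be a reduced curve in it. Let $\bar D$ be a smooth divisor, possibly empty, with no component in $\cC$.

A \emph{flagged sheaf} is a sheaf $F$ supported on $\cC$, without zero-dimensional subsheaves, together with subsheaves $F=F^0\supset\dots\supset F^r=F(-\bar D)$. These are the pure sheaves over $\cC$ on the $r$th root stack of $(S,\bar D)$ \cite{BV}. Let $\omega$ be the canonical bundle of this stack. A morphism $A\otimes\omega^{-1}\to B$ is a map $A\to B\otimes K_S(\bar D)$ that sends $A^{k-1}$ to $B^k\otimes K_S(\bar D)$ for all $k$.

Let $\beta=\beta(F)=\sum n_iC_i$ be the cycle of $F$, and put $\chi(\cO_\beta)=-\beta\cdot(\beta+K_S)/2$. With a separate set of variables $w_p$ for each $p\in\cC\cap\bar D$, define
\[
m(F)=L^{\chi(\cO_\beta)}\,t^{\chi(F)}\,\xi^\beta\prod_{p,k}w_{p,k}^{\dim(F^{k-1}/F^k)_p},\qquad \xi^\beta=\prod\xi_i^{n_i}.
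\]

The Euler form of two flagged sheaves is $-\beta(A)\cdot\beta(B)$. This is Riemann--Roch for sheaves pulled back from $S$. A flagged sheaf differs from such a pull-back by a zero-dimensional sheaf, and zero-dimensional sheaves pair to zero with flagged ones. Indeed, a flagged sheaf is locally the cokernel of a map of free modules that is generically invertible along $\bar D$, so the two free modules have the same $\mu_r$-characters.

Serre duality on the root stack \cite{Ni} now gives
\[
\frac{|\Ext^1(B,A)|}{|\Hom(B,A)|}=L^{\beta(A)\cdot\beta(B)}\,|\Hom(A\otimes\omega^{-1},B)|.
\]
An extension $F$ of $B$ by $A$ has $m(F)=m(A)m(B)L^{-\beta(A)\cdot\beta(B)}$. Hence, summing over the groupoid of extensions of $B$ by $A$,
\begin{equation}\label{hall}
\sum_{0\to A\to F\to B\to0}\frac{m(F)}{|\Aut(A\subset F)|}=\frac{m(A)}{|\Aut A|}\,\frac{m(B)}{|\Aut B|}\,|\Hom(A\otimes\omega^{-1},B)|.
\end{equation}

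\subsection{\bf The recursion}
A \emph{global chain} is a finite, possibly empty, sequence of nonzero flagged sheaves $A_j$ with generically surjective maps $\cO\to A_1$ and $A_j\otimes\omega^{-1}\to A_{j+1}$. It has no automorphisms. Let
\[
PT=\sum_{\text{chains}}\ \prod_jm(A_j).
\]

A class $\cT$ of flagged sheaves is \emph{admissible} if it is closed under extensions and pure quotients, and has finitely many members with given $\beta$ and with $\chi$ bounded from above. For a sheaf $N$ on the root stack put
\[
\Theta_\cT(N)=\sum_{F\in\cT}\frac{m(F)}{|\Aut F|}\,|\Hom(N,F)|.
\]
Thus $\Theta_\cT(0)$ counts sheaves, and $\Theta_\cT(\cO)$ counts sheaves with a section.

\begin{proposition}\label{REC}
(i) For a coloring $(\la^i)$ put $\Sigma_j=\sum_i\la^i_jC_i$. Then
\begin{equation}\label{euler}
PT=\sum_{(\la^i)}\ \prod_i\xi_i^{|\la^i|}\,t^{-n(\la^i)K_S\cdot C_i}\cdot q^{\sum_j\chi(\cO_{\Sigma_j})}\prod_{p\in\cC}Z_p .
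\end{equation}
Here $Z_p$ is the series $Z(G,\bar D)$ of the colored germ $G$ at $p$ if $p\in\bar D$, and $Z(G)$ otherwise.

(ii) Suppose that an admissible class $\cT$ contains all terms of all chains of total cycle $\le\beta_0$. Then $\Theta_\cT(\cO)=PT\cdot\Theta_\cT(0)$ modulo the monomials $\xi^\beta$ with $\beta\not\le\beta_0$.
\end{proposition}

\begin{proof}
(i) The composed maps identify $A_j$ with a sheaf of rational sections of $K_S^{1-j}$ on an effective divisor $\Sigma_j$, and $\Sigma_1\ge\Sigma_2\ge\cdots$. So a global chain is a collection of local chains, standard at almost all points. It remains to note that
\[
\chi(A_j)=\chi(\cO_{\Sigma_j})-(j-1)K_S\cdot\Sigma_j+(\text{the sum of the local degrees}).
\]

(ii) Given $s:N\to F$, let $A$ be the saturation of its image. If $A\in\cT$, then $F\in\cT$ exactly when $F/A\in\cT$. So \eqref{hall} gives
\[
\Theta_\cT(N)=\Theta_\cT(0)+\sum_{N\to A}m(A)\,\Theta_\cT(A\otimes\omega^{-1}).
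\]
The sum is over the isomorphism classes of generically surjective maps to nonzero $A$, provided that all these $A$ lie in $\cT$. Start from $N=\cO$ and iterate.
\end{proof}

Fix an ample $H$, and define the slope as $\chi/(H\cdot\beta)$. Let $\cT_T$ consist of the flagged sheaves whose underlying sheaf has all Harder--Narasimhan slopes $\ge-T$. This class is admissible. The sheaf $A_j$ receives a generically surjective map from $K_S(\bar D)^{1-j}$. Hence (ii) applies to $\cT_T$ for any given $\beta_0$ and large $T$.

\section{\sc Smooth curves}

\begin{proposition}\label{SMOOTH}
If $C$ is smooth and transversal to $D$, then $Z(C_\la,D)=t^{-n(\la)}P^\sharp_\la$. In particular, $Z(C_\la)=1/c_\la$.
\end{proposition}

\begin{proof}
Take $S=\PP^1\times\PP^1$ and $\cC=\PP^1\times\{0\}$. Let $\bar D$ consist of the fibers over $0,\infty,1$, with the variables $w$, $w'$ and $(1,v,0,\ldots)$. Put
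\[
F_\la=Z(C_\la,D)/Z(C_\la),\qquad \mathbf Z_\la=\prod_{p\in\PP^1}Z(C_\la)_p .
\]
By \eqref{euler},
\begin{equation}\label{three}
PT=\sum_\la(q\xi)^{|\la|}\,t^{2n(\la)}\,\mathbf Z_\la\,F_\la(w)F_\la(w')F_\la(1,v).
\end{equation}
We will compute this series modulo $v^2$ by Proposition \ref{REC}(ii).

{\sf The indecomposables.} A flagged sheaf is now a vector bundle with three flags and a nilpotent endomorphism preserving them. Let $\cT$ be the class where the bundle has no summand of degree $<-T$.

A bundle with flags at $0,\infty$ is a direct sum of line bundles $(d,i,j)$. Here $d$ is the degree and $i,j$ are the positions of the two jumps. The sheaf of flag-preserving maps from $(d,i,j)$ to $(d',i',j')$ is $\cO(d'-d-[i'<i]-[j'<j])$. We order the line bundles by the existence of a nonzero map. When there is one, there is also one that is nonzero at the point $1$.

The terms linear in $v$ come from bundles with a line in the fiber at $1$. Using automorphisms, we can make the generator of the line a sum of basis vectors of pairwise incomparable summands. So such an object is a sum of line bundles and one indecomposable. The latter is given by an antichain and has only scalar endomorphisms.

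Two line bundles are incomparable if and only if $i\ne i'$, $j\ne j'$, and, taking $i<i'$,
\[
d'=d\ \text{ when } j'<j,\qquad d'=d-1\ \text{ when } j'>j .
\]
Therefore, given two $n$-element sets of positions and the total degree, there is exactly one antichain. Its degrees differ by at most one, so it has $h^0=\max(\chi,0)$.

{\sf The count.} The weighted number of nilpotent endomorphisms is multiplicative over the isotypic components. By the Fine--Herstein count of nilpotent matrices, an indecomposable of weight $m$ contributes to $\Theta_\cT(0)$ the factor
\[
\eta(m)=\sum_{k\ge0}\frac{L^{k^2-k}}{|GL_k(\kk)|}\,m^k,\qquad \frac{\eta(Lm)}{\eta(m)}=\frac1{1-m}.
\]
Its contribution to $\Theta_\cT(\cO)$ is $\eta(L^{h^0}m)$.

The line bundles have $m=L\xi t^{d+1}w_iw'_j$, and together they contribute $\Pi(q\xi w,w')$ to the ratio. For the antichains we use
\[
\sum_{\chi\ge1}\frac{L^\chi-1}{L-1}\,t^\chi=\frac t{(1-q)(1-t)}.
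\]
We obtain, modulo $v^2$,
\begin{equation}\label{threeb}
PT=\Pi(q\xi w,w')\Bigl(1+\frac{v\,t}{(1-q)(1-t)}\sum_{n\ge1}(L\xi)^ne_n(w)e_n(w')\Bigr).
\end{equation}

{\sf The eigenvectors.} Compare \eqref{three} and \eqref{threeb} at $v=0$. In degree $n\le r$, the rank of the tensor \eqref{cauchy} equals the number of terms in \eqref{three}. So the $F_\la$ with $|\la|=n$ form a basis of the symmetric functions of degree $n$.

Now compare the terms linear in $v$, using \eqref{cauchyB}. It follows that each $F_\la$ is an eigenvector of the operator $P^\sharp_\sigma\mapsto B_\sigma P^\sharp_\sigma$. Its eigenvalues $B_\sigma=\sum_{(i,j)\in\sigma}L^{j-1}t^{j-i}$ are distinct. Hence $F_\la=P^\sharp_\sigma/P_\sigma(\ep_0)$ for some $\sigma$.

To see that $\sigma=\la$, let $C=\{y=0\}$. Extend the flags periodically by $A_j^{k+r}=xA^k_j$, and put $w_{k+r}=tw_k$. Filter $K_j=\kk((x))[y]/(y^{\la_j})$ by the powers of $y$. Let $N(j,i)$ be the least $k$ for which $y^{i-1}\notin\operatorname{gr}A_j^k$. The conditions on a flagged chain imply that $U(j,i)=N(j,i)+(j-1)r$ is a semistandard tableau of shape $\la$ with positive entries. The weight of the chain is $t^{-n(\la)}\prod w_{U(j,i)}$, and the tableau $U(j,i)=j$ does occur.

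So the lowest coefficient in $t$ of $Z(C_\la,D)$ has the leading monomial $w^\la$. The lowest coefficient of $P_\sigma^\sharp$ is the Schur function $s_\sigma$. Thus $\sigma=\la$.

{\sf The normalization.} Formulas \eqref{dual}, \eqref{cauchy} and \eqref{three} now give
\[
\mathbf Z_\la=\frac1{c_\la c'_\la}=\prod_{p\in\PP^1}\frac1{c_\la(q^{\deg p},t^{\deg p})}.
\]
Put $\rho_L(t)=c_\la Z(C_\la)\in1+t\mathbb Z[[t]]$. Then $\prod_p\rho_{L^{\deg p}}(t^{\deg p})=1$ for every $L$. Suppose that $n>0$ is the least exponent for which some $\rho_L$ has a nonzero coefficient. The coefficient of $t^n$ in the product is $L+1$ times that coefficient, a contradiction. So $\rho_L=1$ for all $L$.
\end{proof}

\section{\sc Blowing up}

\subsection{\bf The global formula}
Let $\pi:\tl S\to S$ be the blow-up of a rational point $o\in\cC\cap\bar D$, and let $m_i$ be the multiplicity of $C_i$ at $o$. On $\tl S$ we use the curve $\pi^{-1}\cC$, the strict transform $\tl D$ of $\bar D$, and the variable $Q$ for $E$. Let $PT_E$ be the series for the curve $E$ alone. By \eqref{euler} and Proposition \ref{SMOOTH},
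\begin{equation}\label{pte}
PT_E=\sum_\mu Q^{|\mu|}o_\mu P^\sharp_\mu(w)=\Omega^\sharp(Qw).
\end{equation}

\begin{proposition}\label{BLOW}
The coefficient of $\prod\xi_i^{n_i}$ in $PT_{\tl S}/PT_E$ is a polynomial in $Q$ of degree at most $\sum n_im_i$. The coefficient of this power of $Q$ equals the coefficient of $\prod\xi_i^{n_i}$ in $PT_S$.
\end{proposition}

\begin{proof}
Call a sheaf $F$ on $\tl S$ \emph{generated} if $\Hom(F,\cO_E(-1))=0$. Then $\pi^*\pi_*F\to F$ is onto and $R^1\pi_*F=0$; see \cite[Section 1]{NY}. Generated sheaves are closed under quotients and extensions.

Let $\tl\cT$ consist of the flagged sheaves $F$ that are generated and for which $\pi_*F$, modulo its zero-dimensional torsion, has all slopes $\ge-T$. Let $\cT^+\subset\tl\cT$ consist of those supported on $E$. Both classes are closed under extensions and pure quotients.

A member of $\cT^+$ is generated by its $\chi(F)$ global sections, so $\cT^+$ is admissible. The description below shows that $\tl\cT$ is admissible too. Since $K_{\tl S}(\tl D)=\pi^*K_S(\bar D)$, the $j$th term of a chain receives a generically surjective map from $\pi^*K_S(\bar D)^{1-j}$. Thus Proposition \ref{REC}(ii) applies to $\cT^+$, and to $\tl\cT$ for large $T$.

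Each $F\in\tl\cT$ has a largest generated subsheaf $F^+$ supported on $E$. The quotient $F'$ is pure and has no such subsheaf; equivalently, $\pi_*F'$ is pure. Let $\cT'$ be the class of these $F'$.

The bundle $K_{\tl S}(\tl D)$ is trivial near $E$, so $\Hom(F^+\otimes\omega^{-1},F')=0$. Also $H^1(F^+)=0$, so $h^0(F)=h^0(F^+)+h^0(F')$. By \eqref{hall},
\[
\Theta_{\tl\cT}(N)=\Theta_{\cT^+}(N)\,\Theta_{\cT'}(N)\qquad\text{for }N=0\text{ and }N=\cO .
\]
Therefore $PT_{\tl S}/PT_E=\Theta_{\cT'}(\cO)/\Theta_{\cT'}(0)$ in any given range of the $n_i$.

Let $F'\in\cT'$, and let $M=\pi_*F'$ have the cycle $\sum n_iC_i$. Locally $M$ is the cokernel of an injective square matrix. Hence $\pi^*M$ is pure, its cycle is the total transform, and $\pi_*\pi^*M=M$. The sheaf $F'$ is a quotient of $\pi^*M$ by a subsheaf supported on $E$, and $\chi(F')=\chi(M)$. So each $M$ comes from finitely many $F'$. The multiplicity of $E$ in $F'$ is at most $\sum n_im_i$, with equality exactly when $F'=\pi^*M$.

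The passage from $M$ to $\pi^*M$ preserves the flags, the automorphisms, $h^0$, $\chi$ and $\chi(\cO_\beta)$. Thus both series $\Theta_{\cT'}$ satisfy the stated degree bound in $Q$, and their top parts are the corresponding series $\Theta_{\cT_T}$ on $S$. This property passes to the ratio.
\end{proof}

\subsection{\bf The local formula}
For a smooth germ $D$ that is not a branch of $G$, put
\[
W_{G,D}(\la)=q^{-(\nu(G,D),\la)}\,c_\la\,Z(G\cup D_\la).
\]
Abbreviate $W_p=W_{G_p,E}$, $\nu=\nu(G)$ and $\nu_0=\nu(G_0,E)$, where $0=E\cap\tl D$. The dots below stand for lower powers of $Q$.

\begin{proposition}\label{LOCAL}
One has
\begin{multline}\label{loc}
\sum_\mu Q^{|\mu|}o_\mu\,t^{n(\mu)}q^{-(\nu_0,\mu)}Z(G_0\cup E_\mu,\tl D)\prod_{p\ne0}W_p(\mu)\\
=\theta_\nu\,\Omega^\sharp(Qw)\bigl(Q^{|\nu|}Z(G,D)+\ldots\bigr).
\end{multline}
In particular, at $w=(1,0,\ldots)$,
\begin{equation}\label{locb}
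\sum_\mu Q^{|\mu|}o_\mu P_\mu(\ep_0)\prod_{p\in E}W_p(\mu)=\theta_\nu\,\Omega(Q\ep_0)\bigl(Q^{|\nu|}Z(G)+\ldots\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Each coefficient in \eqref{loc} counts ideals of bounded codimension, so it depends only on finite jets of the $\phi_i$. We may therefore assume that the $\phi_i\in\kk[x][y]$ are Weierstrass polynomials whose product has nonzero discriminant. Only the $\Phi_j$ enter the formula, so it does not matter if the $\phi_i$ split further.

Let $\cC\subset S=\PP^1\times\PP^1$ be the closure of this curve. Let $\bar D$ be the union of the fiber $x=0$ and a closed fiber transversal to $\cC$. Apply Proposition \ref{BLOW}, and expand both series by \eqref{euler}.

The local factors away from the origin are the same on $S$ and $\tl S$, and they are nonzero. By Proposition \ref{SMOOTH}, the second fiber contributes for each component a multiple of $P^\sharp_{\la^i}$ in its own variables. Products of these functions are linearly independent. Hence Proposition \ref{BLOW} holds for each coloring separately, and the factors away from the origin cancel.

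It remains to compare the monomials in \eqref{euler}. Let $\tl\Sigma_j$ be the strict transform of $\Sigma_j$, and let $\mu$ be the color of $E$. Then
\begin{align*}
\chi(\cO_{\tl\Sigma_j+\mu_jE})&=\chi(\cO_{\Sigma_j})+\binom{\nu_j}2+\binom{\mu_j+1}2-\nu_j\mu_j,\\
K_{\tl S}\cdot(\tl\Sigma_j+\mu_jE)&=K_S\cdot\Sigma_j+\nu_j-\mu_j .
\end{align*}
So the ratio of the monomials is $\theta_\nu^{-1}q^{|\mu|+n(\mu^{tr})}t^{n(\mu)}q^{-(\nu,\mu)}$. The product of the factors $Z(E_\mu)$ over all points of $E$ is $1/(c_\mu c'_\mu)$, and $\nu$ is the sum of the contributions of the points $p\in E$. Together with \eqref{pte}, this gives \eqref{loc}.
\end{proof}

\section{\sc Concluding the proof}

\subsection{\bf Adding a colored axis}
The next proposition is the geometric counterpart of adding a meridian to a link.

\begin{proposition}\label{AXIS}
The polynomial $Z(G,D)$ is symmetric. Write it as $V_{G,D}^\sharp$. Then $W_{G,D}(\la)=V_{G,D}(\ep_\la)$ for all $\la$.
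\end{proposition}

\begin{proof}
We use induction on the number of blow-ups needed to turn the reduced curve $G\cup D$ into a normal crossing divisor. The case of empty $G$ is trivial.

{\sf The node.} Let $G=C_\la$ be smooth and transversal to $D$. Then $V_{G,D}=t^{-n(\la)}P_\la$ by Proposition \ref{SMOOTH}. In \eqref{loc} the degree in $Q$ equals the degree in $w$, and the formula reads
\[
\sum_\mu o_\mu W_{C_\la,E}(\mu)P_\mu=\Omega\cdot\bigl(t^{-n(\la)}\nabla P_\la+\text{terms of degree}<|\la|\bigr).
\]
Lemma \ref{MEHTA} and the invertibility of $\nabla$ give $W_{C_\la,E}(\mu)=g_\la(\ep_\mu)$, where $g_\la-t^{-n(\la)}P_\la$ has degree $<|\la|$.

The function $c_\la W_{C_\la,E}(\mu)$ is symmetric in $\la,\mu$, because the two branches of a node can be interchanged. By \eqref{dual}, so is $c_\la t^{-n(\la)}P_\la(\ep_\mu)$. By induction on $|\la|$, the difference $g_\la-t^{-n(\la)}P_\la$ vanishes at all $\ep_\mu$ with $|\mu|<|\la|$. It is therefore zero by Lemma \ref{MEHTA}.

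{\sf The general case.} The proposition holds for the pairs $(G_0\cup E_\mu,\tl D)$ by induction. So the left side of \eqref{loc} is symmetric, and hence so is $Z(G,D)$. Remove $\sharp$ from \eqref{loc} and substitute $z=\ep_\la$. With $\tl\nu=\nu(G_0,\tl D)$, the factor $Z(G_0\cup E_\mu,\tl D)$ becomes
\[
q^{-(\tl\nu+\mu,\la)}\,c_\la\,Z(G_0\cup E_\mu\cup\tl D_\la).
\]
Thus the left side becomes $q^{-(\tl\nu,\la)}c_\la$ times the left side of \eqref{locb} for the germ $G\cup D_\la$.

Divide both right sides by $\Omega(Q\ep_0)$ and compare the coefficients of $Q^{|\nu|+|\la|}$. By \eqref{omega},
\[
\theta_\nu\theta_\la\,V_{G,D}(\ep_\la)=q^{-(\tl\nu,\la)}\,c_\la\,\theta_{\nu+\la}\,Z(G\cup D_\la).
\]
This is the claim, since $\nu+\tl\nu=\nu(G,D)$.
\end{proof}

Substitute $W_p(\mu)=V_{G_p,E}(\ep_\mu)$ in \eqref{locb} and apply Lemma \ref{MEHTA} at $z=Q\ep_0$. The top coefficient gives
\begin{equation}\label{nabla}
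\theta_{\nu(G)}\,Z(G)=\Bigl\{\nabla\prod_{p\in E}V_{G_p,E}\Bigr\}.
\end{equation}

\subsection{\bf The induction}
We write $\doteq$ for equality up to a factor $\prod_i\kappa_i(\la^i)$. Here $\kappa_i(\la)$ is a monomial in $q,t$ that does not depend on the other colors, and $\kappa_i(\emptyset)=1$. We prove, for all colorings of a fixed germ including its axes, that
\begin{equation}\label{claim}
\{\bO(G;D,D')\}\doteq q^{-\langle G\rangle}Z(G).
\end{equation}

First note that \eqref{claim} implies
\begin{equation}\label{claimb}
f(G,D)\doteq q^{-\langle G\rangle}V_{G,D}\qquad\text{when $D$ has the empty color.}
\end{equation}
Indeed, coloring $D$ by $\la$ multiplies $\bO$ on the left by $\tau_+^k(P_\la(Y))$ for some $k$. By Lemma \ref{PAIR}, the left side of \eqref{claim} becomes $\theta_\la^kP_\la(\ep_0)f(G,D)(\ep_\la)$. By Proposition \ref{AXIS}, the right side becomes $q^{-\langle G\rangle}V_{G,D}(\ep_\la)/c_\la$.

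So \eqref{claimb} holds at each $\ep_\la$, up to an extra monomial that depends only on $\la$. Making all other colors empty shows that this monomial is $1$. A symmetric function is determined by its values at the $\ep_\la$, and \eqref{claimb} follows.

We prove \eqref{claim} by induction on the number of blow-ups in Definition \ref{OPER}. If there are none, it is the case of the node in Proposition \ref{AXIS}. Otherwise Lemma \ref{PAIR} and $\varphi(\bO(G_0;\tl D,E))=\bO(G_0;E,\tl D)$ give
\[
\{\bO(G;D,D')\}=\Bigl\{\nabla\prod_{p\in E}f(G_p,E)\Bigr\}.
\]
By induction, \eqref{claimb} holds for each pair $(G_p,E)$. Let $\tl C_i$ be the strict transforms. Using \eqref{nabla}, we get
\[
\{\bO(G;D,D')\}\doteq q^{-\sum_{i<i'}(\tl C_i\cdot\tl C_{i'})(\la^i,\la^{i'})}\,\theta_{\nu(G)}\,Z(G).
\]
Finally, $\theta_{\nu(G)}\doteq q^{-\sum_{i<i'}m_im_{i'}(\la^i,\la^{i'})}$ and $C_i\cdot C_{i'}=\tl C_i\cdot\tl C_{i'}+m_im_{i'}$. This proves \eqref{claim}.

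Formula \eqref{claimb} is Part (i) of Main Theorem \ref{MAIN}. Part (ii) is its value at $w=(1,0,\ldots)$.

In Part (iii) a flagged chain is a single lattice $A\ni1$ with a $y$-stable flag in $A/xA$. The sum over these flags is the modified Hall--Littlewood polynomial, with parameter $L$, of the Jordan type of $y$ on $A/xA$. Under $p_k\mapsto1-(-a)^k$ it becomes $\prod_{k<g}(1+aL^k)$, where $g$ is the number of Jordan blocks \cite{Mac,GHT}. This $g$ is the number of generators of $A$. It equals $g(I)$ for the dual ideal $I$, because the minimal presentations of $A$ and $I$ over $\cO$ are transposed square matrices. \qed

\section{\sc Applications and examples}

\subsection{\bf Semistable sheaves}
Let $\cC\subset S$ be any reduced curve, with $\bar D=\emptyset$. Let $\zeta_i$ be the zeta function of the part of $C_i$ that lies in the smooth locus of $\cC$. For a singular point $p$, let $\cH_p$ be the superpolynomial of the colored germ at $p$. We take it at $a=0$ and normalize its constant term to $1$.

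For an ample $H$, define the numbers $J_{\beta,\chi}$ slope by slope:
\[
\sum_{\chi/(H\cdot\beta)=s}J_{\beta,\chi}\,\xi^\beta t^\chi=\log\Bigl(1+\sum_{F\text{ semistable of slope }s}\frac{m(F)}{|\Aut F|}\Bigr).
\]
They determine the weighted numbers of semistable sheaves, and $J_{\beta,\chi+H\cdot\beta}=J_{\beta,\chi}$. Suppose that every semistable sheaf of class $(\beta,\chi)$ is geometrically stable. Then
\[
J_{\beta,\chi}=L^{\chi(\cO_\beta)}\,|M_{\beta,\chi}(\kk)|/(L-1),
\]
where $M_{\beta,\chi}$ is the moduli space of such sheaves with the cycle $\beta$.

\begin{theorem}\label{GLOBAL}
(i) {\sf The partition function.} With $\Sigma_j=\sum_i\la^i_jC_i$,
\[
PT=\sum_{(\la^i)}q^{\sum_j\chi(\cO_{\Sigma_j})}\prod_i\Bigl(\xi_i^{|\la^i|}t^{-n(\la^i)K_S\cdot C_i}\prod_{\square\in\la^i}\zeta_i(q^{arm}t^{leg+1})\Bigr)\prod_{p\in\operatorname{Sing}\cC}\cH_p .
\]

(ii) {\sf Semistable sheaves.} Assume that $K_S\cdot C_i\le0$ for all $i$. For each $\beta$ and all sufficiently large $\chi$, the coefficient of $\xi^\beta t^\chi$ in $\log PT$ equals $(L^\chi-1)J_{\beta,\chi}$.
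\end{theorem}

\begin{proof}
Part (i) combines \eqref{euler}, Proposition \ref{SMOOTH} and Main Theorem \ref{MAIN}.

In (ii), tensoring with $K_S^{-1}$ does not lower the slope of any sheaf. So $\Hom(A\otimes K_S^{-1},B)=0$ when all slopes of $A$ exceed those of $B$. By \eqref{hall}, $\Theta_{\cT_T}(0)$ is the product of the semistable series over all slopes $\ge-T$.

Bound the cycles, and choose $T'$ so that the sheaves with all slopes $>T'$ have $H^1=0$. Then $\Theta_{\cT_T}(\cO)$ is the product of two factors. The first is the product of the semistable series of slopes $>T'$, with $t$ replaced by $Lt$. The second counts the sheaves with slopes in $[-T,T']$ together with a section. Now take the logarithm in Proposition \ref{REC}(ii). For each $\beta$, the slopes in $[-T,T']$ contribute only finitely many powers of $t$.
\end{proof}

{\sf Hitchin fibers.} Let $\mathcal N$ be a line bundle of degree $\ge2g-2$ on a curve of genus $g$, and let $S$ be the projective completion of its total space. Higgs bundles twisted by $\mathcal N$ with a given characteristic polynomial are the pure sheaves whose cycle is the spectral curve. The assumption of (ii) holds. Thus the theorem computes the weighted number of points of \emph{every} semistable Hitchin fiber, in any rank and degree. The answer depends only on the zeta functions of the components, their ranks, multiplicities and intersection numbers, and the resolution graphs of the singular points with the Frobenius action. The same applies to any curve on a K3, abelian or del Pezzo surface.

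{\sf Plumbing.} Let the $C_i\cong\PP^1$ have self-intersections $e_i$ and meet transversally at rational points. Then Part (i) becomes
\[
PT=\sum_{(\la^i)}\ \prod_i\frac{(q\xi_i)^{|\la^i|}\,\theta_{\la^i}^{\,e_i}\,t^{2n(\la^i)}}{c_{\la^i}c'_{\la^i}}\ \prod_{\text{edges }ii'}\frac{P_{\la^i}(\ep_{\la^{i'}})}{P_{\la^i}(\ep_0)} .
\]
This is the state sum of the plumbing graph, built from the stable refined $S$- and $T$-matrices of \cite{AS}. For a single smooth curve of any genus, Part (i) gives the product over hooks that appears in the conjectural formulas of \cite{Mo}.

\subsection{\bf Complex curves}

\begin{corollary}
Let $G$ be a colored germ over $\mathbb C$. The identities of Main Theorem \ref{MAIN} hold with the numbers of points replaced by Hodge--Deligne polynomials and with $L=uv$. In particular, these polynomials depend only on the topological type of $G$ and the colors.
\end{corollary}

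\begin{proof}
Fix the power of $t$ and replace the equations by sufficiently close polynomials. Spread them out over a finitely generated ring over which the sequence of blow-ups is defined and has constant combinatorics. By the theorem, the number of points over each finite residue field is one and the same rational function of $L$. It takes integer values, so it is a polynomial. Apply Katz's theorem \cite[Appendix]{HRV}.
\end{proof}

At $L=1$ we have $q=t$, and the left sides become generating functions of Euler characteristics, as in \cite{Ma}.

\subsection{\bf Examples}
{\sf Nodes.} Proposition \ref{AXIS} gives, for any two diagrams,
\[
Z(C_\la\cup D_\mu)=q^{(\la,\mu)}\,t^{-n(\la)}\,P_\la(\ep_\mu)/c_\mu .
\]
For rows this is the Hilbert zeta function of $x^uy^v=0$. For instance, $xy^2=0$ gives
\[
\frac{1-t+q^2t}{(1-t)^2(1-qt)}=1+t+(1+L)t^2+(1+L+L^2)t^3+(1+L+3L^2)t^4+\cdots .
\]
The last coefficient counts the $1+L+L^2$ non-curvilinear ideals of codimension $4$ and the $2L^2$ curvilinear ones tangent to an axis.

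{\sf The cusp.} At $a=0$, the trefoil colored by the row $(2)$ has the superpolynomial $1+q^2t+q^3t+q^4t^2$. Colored by the column $(1,1)$, it has $1+qt+qt^2+q^2t^4$. Hence the ideals on the double cusp $(y^2-x^3)^2=0$, and the pairs of nested ideals on the reduced cusp, are counted respectively by
\[
\frac{1+L^2t^3+L^3t^4+L^4t^6}{(1-t)(1-Lt^2)}\qquad\text{and}\qquad\frac{1+Lt^2+Lt^3+L^2t^6}{(1-t)(1-t^2)} .
\]
Up to a monomial, the substitution $t\mapsto1/(Lt)$ interchanges the two numerators. This is the DAHA super-duality \cite{CD1,CD2}. By Main Theorem \ref{MAIN}, for every branch $\phi$ it relates the Hilbert schemes of $\phi^n=0$ to the flags of $n$ ideals on $\phi=0$.

\end{document}
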